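# The Crepant Resolution Conjecture in K-Theoretic Donaldson–Thomas Theory

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the Donaldson–Thomas crepant resolution conjecture of Bryan, Cadman and Young in equivariant K-theory, for points and for all multi-regular curve classes. The result applies to hard Lefschetz Calabi–Yau 3-orbifolds, toric or not, with a torus action scaling the volume form. We attach K-theoretic invariants to stacks of semistable objects, and show by a rigidity argument that they satisfy a Harder–Narasimhan formula. We deduce, without the hard Lefschetz condition, that the stable pair series is a rational function whose Laurent expansions all count stable objects. One of these expansions is then identified with the Bryan–Steinberg series of the crepant resolution.

## 1. Introduction

### 1.1. Orbifold Donaldson–Thomas Theory

Let $\mathcal X$ be a three-dimensional Calabi–Yau orbifold, with an action of a torus $\mathsf T$ that scales the volume form by a non-trivial weight $\kappa$. The precise hypotheses are in Definition 2.1. They cover quasi-projective toric orbifolds with a fixed point.

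Let $N(\mathcal X)$ be the group of numerical classes of compactly supported sheaves of dimension at most one. Let $N_0(\mathcal X)$ be the subgroup generated by zero-dimensional sheaves. A *curve class* is a coset $\beta\in N(\mathcal X)/N_0(\mathcal X)$. The twisted virtual structure sheaf of Nekrasov and Okounkov [NO16] defines the K-theoretic Donaldson–Thomas (DT) series
$$\mathsf Z^{\rm DT}_\beta(\mathcal X)=\sum_{\alpha\in\beta}q^\alpha\,\chi\big(\mathrm{Hilb}^\alpha(\mathcal X),\widehat{\mathcal O}^{\rm vir}\big).$$
Stable pairs [PT09] give a series $\mathsf Z^{\rm PT}_\beta(\mathcal X)$ in the same way.

Thimm [Thi24] computed $\mathsf Z_0^{\rm DT}$ for $[\mathbb C^2/\mu_r]\times\mathbb C$. He also suggested that the crepant resolution conjecture of [BCY12] should have a refinement to this setting. We prove that refinement.

#### 1.1.1. Main Result

Let $f:Y\to X$ be the crepant resolution of the coarse space given by the McKay correspondence [BKR01]. The orbifold is *hard Lefschetz* if the fibers of $f$ have dimension at most one. The McKay equivalence then gives inclusions
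$$N_0(\mathcal X)\subset N(Y)\subset N(\mathcal X).$$
A curve class $\beta$ is *multi-regular* if it is contained in $N(Y)$. We write $\mathsf Z_{[\beta]}(Y)$ for the part of a series of $Y$ indexed by $\alpha\in\beta$, and set $\mathsf Z_{\rm exc}(Y)=\mathsf Z_{[0]}(Y)$. The series of points on $Y$ is $\mathsf Z_0^{\rm DT}(Y)$.

**Theorem** (Theorem 5.1). *Let $\mathcal X$ be hard Lefschetz.*

*(a) We have*
$$\mathsf Z^{\rm DT}_0(\mathcal X)=\mathsf Z^{\rm DT}_0(Y)\,\mathsf Z^{\rm PT}_{\rm exc}(Y)\,\widetilde{\mathsf Z}^{\rm PT}_{\rm exc}(Y),$$
*where the tilde negates curve classes on $Y$ and preserves Euler characteristics.*

*(b) For every multi-regular curve class $\beta$, the two series*
$$\frac{\mathsf Z^{\rm DT}_\beta(\mathcal X)}{\mathsf Z^{\rm DT}_0(\mathcal X)}\qquad\text{and}\qquad\frac{\mathsf Z^{\rm DT}_{[\beta]}(Y)}{\mathsf Z^{\rm DT}_{\rm exc}(Y)}$$
*are Laurent expansions of the same rational function of $q$.*

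No equivariant parameter is specialized. For $[\mathbb C^2/\mu_r]\times\mathbb C$, part (a) explains the two summands in the plethystic formula of [Thi24]. The first counts points on $Y$, and the second counts exceptional curves.

#### 1.1.2. Rationality

The rational function in (b) exists without the hard Lefschetz condition. Each generic linear function $L:N_0(\mathcal X)\to\mathbb R$ determines an expansion of it, in increasing values of $L$. It also determines a notion of stability, given in Definition 4.3.

**Theorem** (Theorem 4.4, Corollary 4.7). *For every curve class $\beta$ there is a rational function $\mathsf Z_\beta$ whose $L$-expansion, for every generic $L$, is the K-theoretic series of $L$-stable pairs. One of these expansions is $\mathsf Z^{\rm PT}_\beta(\mathcal X)$. The functions $\mathsf Z_\beta$ satisfy the functional equation induced by derived duality.*

#### 1.1.3. Earlier Work

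For numerical invariants, part (a) is due to Calabrese [Cal16]. Part (b) is due to Ross [Ros17] for toric orbifolds with transverse $A$-singularities, and to Beentjes, Calabrese and Rennemo [BCR22] for projective orbifolds. The latter also prove rationality, extending work of Toda [Tod10] and Bridgeland [Bri11], and show that (b) fails as an identity of series. We take the overall plan from them: wall-crossing for pairs, periodicity under twisting, and identification of the last chamber with Bryan–Steinberg pairs [BS16]. Their integration map uses the Behrend function, so it does not see the equivariant parameters.

In K-theory, Liu [Liu20] derived a one-leg version of the conjecture for $[\mathbb C^2/\mu_r]\times\mathbb C$ from conjectural 3d mirror symmetry. Kuhn, Liu and Thimm [KLT23, KLT25] developed wall-crossing for equivariant 3-Calabi–Yau categories, and applied it to the DT, PT and Bryan–Steinberg vertices of smooth threefolds. Our Sections 2.3 and 3 adapt their ideas, and Proposition 5.3 is a global counterpart of their vertex results. The new statements are the comparison between $\mathcal X$ and $Y$ and the rationality theorem for orbifolds.

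### 1.2. Strategy

#### 1.2.1. A Harder–Narasimhan Formula

Following Mochizuki [Moc09] and Joyce [Joy21], we equip objects with complete flags, so that every wall involves only two summands. A master space [Tha96] and the rigidity principle of [NO16] compute the jump across such a wall. We then define the invariant of a stack as a sum over Harder–Narasimhan types of flagged objects. With this definition, the formula of Reineke [Rei03] and Kontsevich–Soibelman [KS08] follows by a short argument, with quantum parameter $-\kappa^{1/2}$.

#### 1.2.2. A Difference Equation

We let the stability parameter go to infinity along a ray determined by $L$. A quadratic estimate shows that the product of the wall-crossing factors converges as an $L$-Laurent series. Twisting by an ample line bundle gives a difference equation for the limit. This equation does not depend on $L$, and its unique solution is rational.

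### 1.3. Future Directions

We treat compact curve classes without insertions. Vertices with infinite legs, which appear in the conjecture of [Liu20], are not covered. The Calabi–Yau condition is essential to our rigidity argument, and it would be interesting to remove it.

## 2. Setup

### 2.1. Orbifolds

An *orbifold* is a connected smooth separated Deligne–Mumford stack over $\mathbb C$ with generically trivial stabilizers.

**Definition 2.1.** Throughout, $\mathcal X$ is a three-dimensional orbifold with coarse space $\pi:\mathcal X\to X$ and an action of a torus $\mathsf T$, satisfying the following.

1. $K_{\mathcal X}\cong\kappa^{-1}\mathcal O_{\mathcal X}$ equivariantly, for a weight $\kappa\ne1$.
2. $\mathcal X$ is an invariant open substack of a projective $\mathsf T$-orbifold $\overline{\mathcal X}$. The latter has an equivariant generating vector bundle $\mathcal G$, and an equivariant very ample line bundle $H$ on its coarse space $\overline X$.
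3. The proper invariant subvarieties of $X$ of dimension at most one all lie in a single proper closed subset $X_0$.

These conditions hold for quasi-projective toric Calabi–Yau orbifolds with a fixed point. Condition 3 also holds if $X$ is equivariantly projective over an affine variety and $X^{\mathsf T}$ is proper.

We may assume that $\mathcal G$ is self-dual and has $\mathcal O$ as a summand. A torus acts trivially on holomorphic top forms of a projective orbifold, so $\mathcal X\neq\overline{\mathcal X}$.

Write $N=N(\mathcal X)$ and $N_0=N_0(\mathcal X)$, viewed inside the numerical Grothendieck group of $\overline{\mathcal X}$. Put $o=[\mathcal O[1]]$ and $\Lambda=\mathbb Zo\oplus N$. Let $\chi(-,-)$ be the Euler form on $\Lambda$, modified by setting $\chi(o,o)=0$. By Serre duality it is antisymmetric, and $\chi(\alpha,o)=\chi(\alpha)$ for $\alpha\in N$.

For $\alpha\in N$ define
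$$\deg\alpha=\chi(\mathcal G,\alpha),\qquad \tau\alpha=\alpha\otimes H,\qquad \partial\alpha=\tau\alpha-\alpha\in N_0,\qquad r(\alpha)=\deg\partial\alpha .$$
Both $\partial$ and $r$ depend only on the curve class. We set $\deg o=r(o)=0$.

We use two standard facts. Quot schemes with fixed $(r,\deg)$ are projective [OS03]. Sheaves on $\overline{\mathcal X}$ with fixed $(r,\deg)$ that are zero-dimensional, or semistable for the slope $\deg/r$, are bounded and have a projective good moduli space [Nir08]. In particular, only finitely many effective curve classes have $r\le d$.

### 2.2. Moduli Spaces on Orbifolds

The results stated in this subsection are proved in Appendix A.

#### 2.2.1. Sheaves and Pairs

Consider the tilted heart in $D^b(\overline{\mathcal X})$ of complexes whose $H^0$ has dimension at most one and whose $H^{-1}$ has no subsheaf of dimension at most one.

**Definition 2.2.** An object of this heart is *small* if it vanishes outside a proper closed subset of $\mathcal X$ of dimension at most one. It is a *pair* if it is isomorphic to $\mathcal O[1]$ outside such a subset. Small objects and pairs form a full subcategory $\mathcal A$, closed under kernels and cokernels. Subobjects and quotients are always taken in $\mathcal A$.

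Small objects are sheaves. A pair $E$ has $H^{-1}(E)=I_C$ for a substack $C$ of dimension at most one. It therefore has a filtration with successive factors
$$\mathcal O_C,\qquad \mathcal O[1],\qquad Q=H^0(E).\tag{2.1}$$
The small quotients of $E$ are the quotients of $Q$. A small subobject is an extension of a subsheaf of $Q$ by a subsheaf of $\mathcal O_C$, so there is a largest one.

A pair is *pure* if it has no zero-dimensional subobject. Ideal sheaves are the pairs with $Q=0$, and PT pairs are the pure pairs with $\dim Q\le 0$. As usual, we regard their moduli spaces as spaces of complexes with trivialized determinant.

#### 2.2.2. Stability

Let $\Theta$ be the affine space of linear functions $\theta:N\to\mathbb R$ with $\theta|_{N_0}=\deg$.

**Definition 2.3.** Let $\theta\in\Theta$ or $\theta=-r$. An object of $\mathcal A$ is *$\theta$-semistable* if $\theta\le0$ on its small subobjects and $\theta\ge0$ on its small quotients.

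The $(-r)$-semistable objects are the zero-dimensional sheaves and the pairs with $\dim Q\le0$.

**Lemma 2.4.** *Fix $d$. The following hold for objects with $r\le d$.*

1. *$\deg\mathcal O_C$ is bounded below.*
2. *For $\theta$ in a compact subset of $\Theta$, the $\theta$-semistable objects form a bounded family.*
3. *The $(-r)$-semistable objects with $\deg$ bounded above form a bounded family.*

#### 2.2.3. Wall Categories

By the stack of pairs we mean the product of $B\mathbb G_m$ with the stack of pairs with trivialized determinant. The stabilizer of any $E\in\mathcal A$ is then $\mathrm{Aut}(E)$.

**Definition 2.5.** Let $\mathcal C\subset\mathcal A$ be a full subcategory, closed under kernels, cokernels and the extensions that lie in $\mathcal A$. A class $\alpha'$ *divides* $\alpha$ if both $\alpha'$ and $\alpha-\alpha'$ are classes of objects of $\mathcal C$.

We call $\mathcal C$ a *wall category* for $\alpha$ if the following holds for each $\alpha'$ dividing $\alpha$. The objects of class $\alpha'$ form an invariant open substack $\mathfrak M_{\alpha'}$ of finite type, which has a separated good moduli space $M_{\alpha'}$ with proper fixed locus.

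Direct summands of a bounded family are bounded, so only finitely many classes divide $\alpha$. We only ever consider objects in these classes.

A *framing* is an exact faithful functor $V$ from such objects to vector spaces. We require that it extends to families, giving equivariant vector bundles, and that $\dim V$ is linear in the class.

**Lemma 2.6.** *Framings exist. Let $P$ be an algebraic space with an action of $\mathsf T$ or $\mathsf T\times\mathbb C^*$, equivariantly quasi-projective over $\mathfrak M_\alpha$. Then $P$ has the equivariant resolution property, and there is an equivariant affine bundle $\widetilde P\to P$ with $\widetilde P$ an affine scheme.*

Every rational linear function $\xi$ on $\Lambda$ has a multiple given by pairing with a complex $G$ on $\overline{\mathcal X}$. We may take $G$ equivariant, since every sheaf degenerates to a fixed point of a Quot scheme. The line bundle $\mathcal L_\xi=\det R\mathrm{Hom}(G,E)$ has the following property, up to this multiple:
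$$\textstyle\prod_i GL(U_i)\text{ acts on the fiber at }\bigoplus_i E_i\otimes U_i\text{ by }\prod_i(\det U_i)^{\xi(E_i)}.\tag{2.2}$$
No multiple is needed for $\xi=\chi(\alpha,-)$.

The frame bundle of a framing is an algebraic space, and is therefore affine over $M_\alpha$. So geometric invariant theory (GIT) applies relative to $M_\alpha$. One-parameter subgroups having a limit correspond to filtrations in $\mathcal C$.

A *slope* on $\mathcal C$ is a quotient $\mu=\xi/\rho$ of linear functions, with $\rho>0$ on the non-zero classes dividing $\alpha$. Only finitely many comparisons of slopes occur, so real parameters may always be replaced by rational ones. By GIT for $\mathcal L_{\xi-s\rho}$, the $\mu$-semistable objects of slope $s$ form a wall category $\mathcal C_s$. Its moduli spaces are projective over those of $\mathcal C$.

**Proposition 2.7.** *Let $\theta\in\Theta$ or $\theta=-r$, and let $\alpha$ be the class of a $\theta$-semistable object. Extend $\theta$ to $\Lambda$ so that $\theta(\alpha)=0$. Then the $\theta$-semistable objects with class in $\ker\theta$ form a wall category $\mathcal C^\theta$ for $\alpha$.*

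### 2.3. Virtual Structure

#### 2.3.1. Obstruction Theory

On $\mathfrak M_\alpha$ set
$$\mathbb T=\begin{cases}R\mathrm{Hom}(E,E)[1]&\text{for small objects,}\\ \mathcal O[1]\oplus R\mathrm{Hom}(E,E)_0[1]\oplus\kappa\mathcal O[-2]&\text{for pairs.}\end{cases}$$
The derived moduli stacks of [TV07, STV15] exist for $\overline{\mathcal X}$ by [BLS16]. They give an equivariant map $\mathbb T^\vee\to\mathbb L_{\mathfrak M_\alpha}$ whose cone lies in degrees $\le-2$. The traceless part of $R\mathcal Hom(E,E)$ has proper support in $\mathcal X$, so Serre duality gives
$$\mathbb T^\vee\cong\kappa^{-1}\mathbb T[1].\tag{2.3}$$
This obstruction theory is not perfect, since $H^2(\mathbb T)\neq0$. We correct it with a version of the symmetrized pullback of [KLT23].

#### 2.3.2. Virtual Structure Sheaf

**Definition 2.8.** Let $P$ be a separated algebraic space of finite type with an action of a torus $\mathsf T'$. A difference $T^{\rm vir}$ of equivariant vector bundles is *admissible* if there are

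- an equivariant affine bundle $a:\widetilde P\to P$ with $\widetilde P$ affine, and
- an equivariant perfect obstruction theory on $\widetilde P$ with virtual tangent class $a^*T^{\rm vir}+T_a$.

Pullback by $a$ is bijective on the equivariant K-theory of coherent sheaves [Tho87]. We define $\mathcal O_P^{\rm vir}$ by $a^*\mathcal O^{\rm vir}_P=\mathcal O^{\rm vir}_{\widetilde P}$.

Write $\mathsf e(B)=\sum_i(-1)^i\bigwedge^iB^\vee$, extended multiplicatively.

**Lemma 2.9.**

1. *$\mathcal O_P^{\rm vir}$ depends only on $(P,T^{\rm vir})$ and is compatible with products. It is the usual class if $T^{\rm vir}$ comes from a perfect obstruction theory on $P$.*
2. *Let $g:P'\to P$ be smooth, and let $P'$ carry the admissible class $g^*T^{\rm vir}+T_g-B$ for a vector bundle $B$. Then $\mathcal O_{P'}^{\rm vir}=g^*\mathcal O_P^{\rm vir}\otimes\mathsf e(B)$.*
3. *Let $i:F\to P$ be the fixed locus. The fixed part of $T^{\rm vir}|_F$ is admissible. If $N^{\rm vir}$ is the moving part, then $\mathcal O^{\rm vir}_P=i_*\big(\mathcal O_F^{\rm vir}/\mathsf e(N^{\rm vir})\big)$ after localization.*

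*Proof.* For a smooth map of affine schemes the cotangent triangle splits. So perfect obstruction theories pull back, together with their virtual structure sheaves. By Thomas's formula [Th18], whose proof is equivariant, the virtual structure sheaf of a quasi-projective scheme depends only on the K-class of the obstruction theory. Comparing two choices of $\widetilde P$ on their fiber product gives (1). The same comparison on $\widetilde P'\times_P\widetilde P$, with $B$ added as a trivial obstruction, gives (2).

For (3), the fixed locus $\widetilde F$ of $\widetilde P$ is an affine bundle over $F$. The fixed part of the obstruction theory on it proves admissibility. Apply virtual localization [Qu18] on $\widetilde P$. The virtual normal class contains the extra term $T_a^{\rm mov}$. This is the normal bundle of $\widetilde F$ in $a^{-1}(F)$, so its Euler class cancels upon pushing forward to $a^{-1}(F)$. ∎

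**Lemma 2.10.** *Let $P$ be separated and as in Lemma 2.6, with $g:P\to\mathfrak M_\alpha$ smooth. Then the class*
$$T^{\rm vir}=g^*\mathbb T+T_g-\kappa\,\Omega_g$$
*is admissible.*

*Proof.* Put $h=g\circ a$. Since $\widetilde P$ is affine, the map $\Omega_h[-1]\to h^*\mathbb L_{\mathfrak M_\alpha}$ lifts equivariantly to $h^*\mathbb T^\vee$. The cone of the lift is an obstruction theory on $\widetilde P$. Its dual $\mathbb F$ has amplitude $[0,2]$ and class $h^*\mathbb T+T_h$, and $H^2(\mathbb F)=h^*H^2(\mathbb T)$.

Since $P$ is an algebraic space, $\Omega_g$ surjects onto $H^1(g^*\mathbb L_{\mathfrak M_\alpha})$. By (2.3), $\kappa\Omega_g$ therefore surjects onto $g^*H^2(\mathbb T)$. On $\widetilde P$ this lifts to a map $a^*\kappa\Omega_g[-2]\to\mathbb F$, whose cone $\mathbb F'$ has amplitude $[0,1]$. The cone of $\mathbb F'^\vee\to\mathbb F^\vee$ lies in degree $-2$. Hence $\mathbb F'^\vee$ is a perfect obstruction theory, and it has the required class. ∎

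### 2.4. Invariants

Our coefficients are rational functions in the square roots of torus characters. Set
$$y=-\kappa^{1/2},\qquad u=\frac1{y-y^{-1}},\qquad [n]=\frac{y^n-y^{-n}}{y-y^{-1}},\qquad [n]!=[1]\cdots[n].$$

On a connected space with trivial action, a line bundle is a character $t^w$ times a non-equivariant line bundle $\ell$. The operator $\ell-1$ is nilpotent on K-theory. So there is a canonical square root $t^{w/2}\sum_k\binom{1/2}{k}(\ell-1)^k$, which is multiplicative and compatible with pullback. If the fixed locus $F$ of $P$ is proper, we define
$$z(P)=\chi\big(P,\widehat{\mathcal O}^{\rm vir}\big):=\chi\Big(F,\ (\det T^{\rm vir})^{-1/2}\otimes i_*^{-1}\mathcal O_P^{\rm vir}\Big).$$
The twist in [Thi24] differs from this one by $q^\alpha\mapsto(-1)^{\chi(\alpha)}q^\alpha$. This substitution does not affect Theorem 5.1.

**Lemma 2.11.** *Let $g:P'\to P$ be a bundle of complete flags in a vector bundle of rank $n$. If $P'$ carries the class $g^*T^{\rm vir}+T_g-\kappa\Omega_g$, then $z(P')=[n]!\,z(P)$.*

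*Proof.* Put $m=\binom n2$. By Lemma 2.9(2), the extra factor on $P'$ is
$$\kappa^{m/2}\,\Omega_g^m\otimes\mathsf e(\kappa\Omega_g)=\sum_p(-1)^{m-p}\kappa^{p-m/2}\,\Omega^p_g .$$
We have $Rg_*\Omega_g^p=\mathcal O^{b_{2p}}[-p]$, where $b_{2p}$ is a Betti number of the flag variety. So the factor pushes forward to $\sum_pb_{2p}\,y^{2p-m}=[n]!$. ∎

## 3. Wall-Crossing

In this section $\mathcal C$ is a wall category for a class $\alpha$.

### 3.1. Flagged Objects

Choose framings $V^1,\dots,V^k$ and put $n_a=\dim V^a(\alpha)$. The set of *labels* is $I=\bigsqcup_a\{1,\dots,n_a\}$. Labels in different blocks are incomparable.

A *type* is a tuple $v=(\alpha',S)$, where $\alpha'\ne0$ divides $\alpha$, and $S\subset I$ has $\dim V^a(\alpha')$ elements in the $a$-th block. A *flagged object* of type $v$ is an object $E$ of class $\alpha'$ with a complete flag in each $V^a(E)$. The successive quotients $L_i$ of the flags are labelled by $S$ in increasing order.

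Subobjects and quotients inherit flags and complementary sets of labels. For types with disjoint labels set
$$\langle v_1,v_2\rangle=\chi(\alpha_1,\alpha_2)+\#\{(i,j)\in S_1\times S_2:i>j\}-\#\{(i,j)\in S_1\times S_2:i<j\}.$$

Take a slope $\xi/\rho$, and weights $w_i$ with $w_i>w_j$ whenever $i<j$. Put
$$\sigma(v)=\frac{\xi(\alpha')+\sum_{i\in S}w_i}{\rho(\alpha')}.$$
We call $\sigma$ *generic* if it takes different values on any two types with disjoint labels.

By the Hilbert–Mumford criterion, $\sigma$-stability is GIT stability on the flag bundle over $\mathfrak M_{\alpha'}$. For generic $\sigma$, the stable flagged objects of type $v$ thus form an algebraic space $P_v(\sigma)$, projective over $M_{\alpha'}$.

Trivializing one line $L_i$ identifies $P_v(\sigma)$ with an open substack of the total space of $L_i$. Lemma 2.10 gives the admissible class
$$T^{\rm vir}=\mathbb T+T_{\rm Fl}-\kappa\,\Omega_{\rm Fl}+1-\kappa,\qquad T_{\rm Fl}=\sum_{i<j}L_i^{-1}L_j .$$
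It does not depend on the chosen line. We write $z_\sigma(v)=z(P_v(\sigma))$.

### 3.2. Rigidity

For fixed $\rho$, each equation $\sigma(v_1)=\sigma(v_2)$ is a hyperplane in the space of $(\xi,w)$. Its $w$-coefficients determine $\{S_1,S_2\}$ and the ratio $c=\rho(\alpha_1)/\rho(\alpha_2)$. Its $\xi$-coefficients then determine $\alpha_1-c\alpha_2$. So the hyperplane and the sum $v_1+v_2$ together determine $\{v_1,v_2\}$.

Let $\sigma_0$ lie on exactly one hyperplane, and let $\sigma_\pm$ be nearby generic points on its two sides. The space $P_v$ can change only if $v=v_1+v_2$ with $\sigma_0(v_1)=\sigma_0(v_2)$. This decomposition is unique, and $P_{v_1}$, $P_{v_2}$ do not change.

**Proposition 3.1.** *Suppose $\sigma_+(v_1)<\sigma_+(v_2)$. Then*
$$z_{\sigma_+}(v)-z_{\sigma_-}(v)=[\langle v_1,v_2\rangle]\;z(v_1)\,z(v_2).$$

*Proof.* Write $v=(\alpha',S)$, and choose $i\in S_1$ and $j\in S_2$. Let $\mathbb M$ parametrize $\sigma_0$-semistable flagged objects of type $v$ together with a non-zero vector $(e_i,e_j)\in L_i\oplus L_j$, subject to two conditions:

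- if $e_i=0$, there is no subobject of type $v_2$;
- if $e_j=0$, there is no subobject of type $v_1$.

This is a GIT quotient of the bundle of lines $\ell\subset L_i\oplus L_j$. Indeed, perturb the polarization so that a subobject with labels $S'$ gets the additional weight $\epsilon\big(\delta-\frac12|S'\cap\{i,j\}|\big)$. Here $\delta=1$ if $\ell\subset\bigoplus_{k\in S'\cap\{i,j\}}L_k$, and $\delta=0$ otherwise. For small $\epsilon>0$, both stability and semistability are the conditions above.

So we get a projective map $p:\mathbb M\to M_{\alpha'}$. The space $\mathbb M$ is open in a vector bundle over the flag bundle, so Lemma 2.10 applies. Let $\mathbb C^*$ scale $e_j$ with weight $\zeta$.

*Fixed loci.* A $\mathbb C^*$-fixed family splits into weight spaces, which are semistable of the same $\sigma_0$-slope. If there is one weight, then $e_i=0$ or $e_j=0$. Otherwise the summands have types $v_1,v_2$, and both $e_i$ and $e_j$ are non-zero. So the fixed locus is
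$$P_v(\sigma_+)\ \sqcup\ P_v(\sigma_-)\ \sqcup\ \big(P_{v_1}\times P_{v_2}\big).$$
On each piece, the fixed part of $T^{\rm vir}$ is the class defined in Section 3.1. The moving part is $\mathcal N-\kappa\mathcal N^\vee$, with $\mathcal N$ of weight $\zeta$.

On the first two pieces $\mathcal N$ has rank $-1$ and $1$, respectively. On the third, $E_1$ has trivial weight and $E_2$ has weight $\zeta^{-1}$. Hence
$$\mathcal N=-R\mathrm{Hom}(E_2,E_1)+\sum_{a>b}L_aL_b^{-1}-\kappa\sum_{a<b}L_aL_b^{-1},\qquad a\in S_1,\ b\in S_2,$$
which has rank $\langle v_1,v_2\rangle$.

*Absence of poles.* We claim that $z(\mathbb M)$ is a Laurent polynomial in $\zeta$. At a polystable object $\bigoplus E_a\otimes U_a$, the stabilizer acts on $\det\mathbb T$ by $\prod_a(\det U_a)^{-2\chi(\alpha',E_a)}$. By (2.2), stabilizers of closed points act trivially on $\det\mathbb T\otimes\mathcal L^{2}_{\chi(\alpha',-)}$. This bundle therefore descends to an equivariant line bundle $\mathcal K$ on $M_{\alpha'}$ [Alp13, Theorem 10.3].

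The determinant of $T_g-\kappa\Omega_g$ is a square times a power of $\kappa$. So $\det T^{\rm vir}=\mathcal J^2\otimes p^*\mathcal K$ up to a power of $\kappa$, for an equivariant line bundle $\mathcal J$ on $\mathbb M$.

As $p$ is proper and $\mathbb C^*$-invariant, $p_*(\mathcal O^{\rm vir}\otimes\mathcal J^{-1})$ lies in $K_{\mathsf T}(M_{\alpha'})[\zeta^{\pm1}]$. Localize this class to $M_{\alpha'}^{\mathsf T}$, multiply by $\mathcal K^{-1/2}$ and take the Euler characteristic. The result is $z(\mathbb M)$, up to a power of $\kappa^{1/2}$. None of these operations involves $\zeta$, which proves the claim.

*Limits.* In the localization formula, the normal class $\mathcal N-\kappa\mathcal N^\vee$ contributes the factor
$$y^{\operatorname{rk}\mathcal N}\ \frac{\mathsf e(\kappa\mathcal N^\vee)}{\mathsf e(\mathcal N^\vee)} .$$
For a line bundle $w$ this is $y(1-w/\kappa)/(1-w)$. So the factor tends to $y^{\operatorname{rk}\mathcal N}$ as $\zeta\to0$, and to $y^{-\operatorname{rk}\mathcal N}$ as $\zeta\to\infty$.

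A Laurent polynomial with two finite limits is constant. Equating the limits gives
$$(y-y^{-1})\big(z_{\sigma_-}(v)-z_{\sigma_+}(v)\big)+\big(y^{\langle v_1,v_2\rangle}-y^{-\langle v_1,v_2\rangle}\big)z(v_1)z(v_2)=0.\qquad∎$$

### 3.3. The Harder–Narasimhan Formula

**Definition 3.2.** For generic $\sigma$, set
$$\mathsf A_{\mathcal C}(\alpha)=\frac1{\prod_a[n_a]!}\sum_{\substack{v_1+\dots+v_m=(\alpha,I)\\ \sigma(v_1)>\dots>\sigma(v_m)}}y^{\sum_{b<c}\langle v_b,v_c\rangle}\prod_{b=1}^m u\,z_\sigma(v_b),$$
and put $\mathsf A_{\mathcal C}(0)=1$.

We will use the standard formula for quantum multinomial coefficients. Sum over all partitions of $\{1,\dots,n\}$ into sets $S_1,\dots,S_m$ of given sizes. Then
$$\sum y^{\sum_{b<c}(\#\{i>j\}-\#\{i<j\})}=\frac{[n]!}{\prod_b[\,|S_b|\,]!},\tag{3.1}$$
where $(i,j)$ runs over $S_b\times S_c$.

**Lemma 3.3.** *$\mathsf A_{\mathcal C}(\alpha)$ is independent of $\sigma$ and of the framings.*

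*Proof.* Cross one hyperplane, with label sets $S_1,S_2$. A term changes only if it contains a type $v=v_1+v_2$ as in Proposition 3.1, or contains both $v_1$ and $v_2$. In the second case these two types are adjacent and exchange places. Splitting $v$ matches the two kinds of terms. Up to a common factor, two matched terms change in total by
$$u\big(z_{\sigma_+}(v)-z_{\sigma_-}(v)\big)+u^2z(v_1)z(v_2)\big(y^{-\langle v_1,v_2\rangle}-y^{\langle v_1,v_2\rangle}\big)=0 .$$
So the sum is independent of $(\xi,w)$. It is then locally constant in $\rho$, and the possible $\rho$ form a convex set.

Now add a framing whose weights are very small. Each $P_v$ is replaced by a flag bundle over it, and the order of the types is unchanged. By Lemma 2.11 and (3.1), summing over the distributions of the new labels multiplies the sum by $[n_{k+1}]!$. So $\mathsf A_{\mathcal C}(\alpha)$ is unchanged. Two collections of framings are compared through their union. ∎

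**Theorem 3.4.** *For any slope $\mu$ on $\mathcal C$,*
$$\mathsf A_{\mathcal C}(\alpha)=\sum_{\substack{\alpha_1+\dots+\alpha_m=\alpha\\ \mu(\alpha_1)>\dots>\mu(\alpha_m)}}y^{\sum_{b<c}\chi(\alpha_b,\alpha_c)}\prod_b\mathsf A_{\mathcal C_{\mu(\alpha_b)}}(\alpha_b).$$
*If $\alpha$ is a class of pairs whose only divisors are $0$ and $\alpha$, then $\mathsf A_{\mathcal C}(\alpha)=u\,z(M_\alpha)$.*

*Proof.* Use one framing, the slope $\mu=\xi/\rho$, and very small generic weights $w$. A flagged object is then $\sigma$-stable exactly when its underlying object lies in some $\mathcal C_s$, and it is stable there for $w/\rho$.

In Definition 3.2, group consecutive types with equal $\mu$. Suppose a group has total type $(\alpha_b,S_b)$. The sum over its decompositions is $[\,|S_b|\,]!\ \mathsf A_{\mathcal C_{\mu(\alpha_b)}}(\alpha_b)$. Summing over the sets $S_b$ with (3.1) gives the formula.

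In the last case there is a single term, which is the flag bundle over $M_\alpha$. Apply Lemma 2.11. ∎

**Remark 3.5.** By Lemmas 2.9 and 3.3, $\mathsf A$ is preserved by any exact equivalence that identifies the stacks equivariantly, together with the class of $\mathbb T$.

The same holds for an anti-equivalence. One dualizes the framing, reverses the labels, and negates $\xi$ and $w$. This identifies the spaces $P_v$. It reverses both the order of the types and the form $\langle-,-\rangle$, so Definition 3.2 is unchanged.

## 4. Wall-Crossing for Orbifolds

### 4.1. Generating Series

Fix $d\geq1$. Let $R$ be the algebra with basis $x^\alpha$, where $\alpha\in N\cup(o+N)$ has an effective curve class, possibly zero, and $r(\alpha)\le d$. The product is
$$x^\alpha x^{\alpha'}=y^{\chi(\alpha,\alpha')}x^{\alpha+\alpha'},$$
read as zero if $\alpha+\alpha'$ is outside this range.

Let $L:N_0\to\mathbb R$ be linear, and extend it arbitrarily to $\Lambda$. Let $R_L$ be the completion consisting of series with finitely many terms below each value of $L$. We identify series of pairs with series in $q$ by $x^{o+\alpha}\leftrightarrow q^\alpha$.

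A *wall* in $\Theta$ is a hyperplane $\theta(\alpha)=0$, where $\alpha\in N$ has a non-zero effective curve class and $r(\alpha)\le d$. The function $\theta-\deg$ depends only on the curve class, and $\deg$ is integral. So the walls are locally finite. A point on no wall is *generic*.

Define
$$\mathbf W_\theta=\sum_{\alpha\in N}\mathsf A_{\mathcal C^\theta}(\alpha)\,x^\alpha,\qquad \mathbf Z^\theta=\sum_{\alpha\in o+N}z(M^\theta_\alpha)\,x^\alpha,$$
where $M_\alpha^\theta$ is the moduli space of $\theta$-semistable objects, and $\theta$ is generic in the second sum. By Lemma 2.4 these sums are finite for $\theta\in\Theta$. By the same lemma, $\mathbf W_{-r}$, $\mathsf Z^{\rm DT}$ and $\mathsf Z^{\rm PT}$ lie in $R_{\deg}$.

**Lemma 4.1.** *We have $\mathbf W_{-r}\,\mathsf Z^{\rm PT}=\mathsf Z^{\rm DT}\,\mathbf W_{-r}$. If $\theta$ lies on exactly one wall, and $\theta_\pm=\theta\pm\epsilon r$ for small $\epsilon>0$, then*
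$$\mathbf W_\theta\,\mathbf Z^{\theta_+}=\mathbf Z^{\theta_-}\,\mathbf W_\theta .$$

*Proof.* Apply Theorem 3.4 to a class of pairs in $\mathcal C^\theta$, with the two slopes $\pm\operatorname{rk}/\dim V$. Small objects have slope zero, and pairs have rank $-1$.

For the plus sign, the semistable pairs are those with no small subobject in $\mathcal C^\theta$. These are the $\theta_+$-semistable pairs. For the minus sign they are those with no small quotient in $\mathcal C^\theta$, which are the $\theta_-$-semistable pairs. For $\theta=-r$ we get PT pairs and ideal sheaves, respectively. Equate the two expressions for $\mathsf A_{\mathcal C^\theta}$. ∎

For generic $\theta$ define the following products, with $s$ decreasing from left to right:
$$\mathbf S_\theta=\prod_{s>0}\mathbf W_{\theta-sr}\in R_{\deg},\qquad \mathbf U_\theta=\prod_{0<s\le1}\mathbf W_{\theta-sr}\in R .$$
The first converges because the non-constant terms of $\mathbf W_{\theta-sr}$ have degree at least $s-O(1)$.

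The twist $\tau$ is an automorphism of the subalgebra spanned by the $x^\alpha$ with $\alpha\in N$. It takes $\theta$-semistable sheaves to $(\theta-r)$-semistable ones. By Remark 3.5, $\tau\mathbf W_\theta=\mathbf W_{\theta-r}$. Therefore
$$\tau(\mathbf S_\theta)\,\mathbf U_\theta=\mathbf S_\theta.\tag{4.1}$$

**Lemma 4.2.** *$\mathbf S_\theta$ is constant on chambers, and $\mathbf S_{\theta_+}=\mathbf S_{\theta_-}\mathbf W_\theta$ in the situation of Lemma 4.1. Hence $\mathbf S_\theta\mathbf Z^\theta\mathbf S_\theta^{-1}$ is independent of the generic point $\theta$.*

*Proof.* Let $\theta\in\Theta$ be arbitrary, and let $\theta'$ be close to it. For small $|s|$, the $(\theta'-sr)$-semistable sheaves are exactly the sheaves in $\mathcal C^\theta$ that are semistable of slope $s$ for $\theta'/r$. So Theorem 3.4 says that $\mathbf W_\theta$ is the ordered product of the $\mathbf W_{\theta'-sr}$ over small $|s|$.

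A given coefficient of $\mathbf S_\theta$ involves only a bounded part of the ray $\theta-sr$. Apply the factorization at each of the finitely many points where this part meets a wall. This proves the first two claims. The last follows from Lemma 4.1. ∎

### 4.2. Rationality

Given $L:N_0\to\mathbb R$, put $\lambda=L\circ\partial$. We call $L$ *generic* if $\lambda(\beta)\ne0$ for all non-zero effective curve classes with $r(\beta)\le d$.

**Definition 4.3.** A pair is *$L$-stable* if $\lambda>0$ on its non-zero small subobjects and $\lambda<0$ on its one-dimensional small quotients.

For $L=\deg$ we have $\lambda=r$, and the $L$-stable pairs are the PT pairs.

**Theorem 4.4.** *For each curve class $\beta$ with $r(\beta)\le d$ there is a rational function $\mathsf Z_\beta$ with the following properties.*

1. *Its denominator is a product of factors $1-y^kq^{\partial\beta'}$, where $k\in\mathbb Z$ and $\beta'$ is non-zero and effective with $r(\beta')\le d$.*
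2. *For every generic $L$, its $L$-expansion is $\sum_{\alpha\in\beta}z(M^L_{o+\alpha})\,q^\alpha$, where $M^L_{o+\alpha}$ is the moduli space of $L$-stable pairs.*

*Moreover, $\mathsf Z^{\rm PT}=\mathbf S_\theta\mathbf Z^\theta\mathbf S_\theta^{-1}$ for every generic $\theta$.*

Fix a generic $L$. Choose a generic $\theta_0$ such that the ray $\theta_t=\theta_0-t\lambda$, $t\ge0$, meets the walls one at a time.

**Lemma 4.5.** *There are constants $c,C>0$ such that the following hold for all $t>0$ and all objects with $r\le d$.*

1. *If $F\neq0$ is small and $(\theta_t-sr)$-semistable with $0\le s\le1$, then $L(F)\ge ct-C$.*
2. *If $E$ is a $\theta_t$-semistable pair, then $L(E)\ge-C$.*

*Proof.* (1) Let $F_1,\dots,F_k$ be the Harder–Narasimhan factors of $F$ for the slope $(\theta_0-sr)/r$, with slopes $s_1>\dots>s_k$. Put $r_i=r(F_i)$ and $\lambda_i=\lambda(F_i)$. By Lemma 2.4, the sheaves $\tau^{-\lfloor s_i\rfloor}F_i$ lie in a fixed bounded family. Hence
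$$L(F_i)=s_i\lambda_i+O(1).\tag{4.2}$$
Semistability of $F$ gives $\sum_{i\le j}(s_ir_i-t\lambda_i)\le0$ for all $j$, with equality for $j=k$. Summation by parts gives $\sum_is_i(s_ir_i-t\lambda_i)\le0$. By Cauchy–Schwarz,
$$t\sum_is_i\lambda_i\ \ge\ \sum_is_i^2r_i\ \ge\ \frac{\big(\sum_is_ir_i\big)^2}{r(F)}\ =\ \frac{t^2\lambda(F)^2}{r(F)} .$$
The number $\lambda(F)$ takes only finitely many values, all non-zero. This proves (1).

(2) Use the slope $\theta_0/r$. Let $F_+$ be the part with positive slopes of the largest small subobject of $E$. Let $F_-$ be the quotient with negative slopes of $H^0(E/F_+)$. The kernel $E_0$ of $E/F_+\to F_-$ is $\theta_0$-semistable, so $L(E_0)=O(1)$.

Each step of the Harder–Narasimhan filtration of $F_+$ has $\theta_0>0$ and $\theta_t\le0$, and hence $\lambda>0$. Likewise, each Harder–Narasimhan quotient of $F_-$ has $\lambda<0$. Summation by parts shows that $\sum s_i\lambda_i\ge0$, both for $F_+$ and for $F_-$. Now use (4.2). ∎

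**Lemma 4.6.** *Fix a class $\alpha$ of pairs. For $t\gg0$, a pair of class $\alpha$ is $\theta_t$-semistable if and only if it is $L$-stable.*

*Proof.* Suppose the semistable locus changes at $t$. Then $\alpha$ is the sum of the classes of a non-zero small object and a pair, both $\theta_t$-semistable. Lemma 4.5 gives $L(\alpha)\ge ct-2C$. So the locus is constant for $t\gg0$.

For a single pair, $\theta_0$ is bounded above on small subobjects and bounded below on small quotients. So the pair is $\theta_t$-semistable for all large $t$ exactly when it is $L$-stable. ∎

*Proof of Theorem 4.4.* Since $\tau$ preserves $\chi$ and fixes $N_0$, each $\partial\beta'$ pairs trivially with $N_0$. So the binomials $1-y^kx^{\partial\beta'}$ commute with each other. Moving a monomial past one of them only changes $k$. We may therefore invert them all, obtaining an algebra $R_{\rm rat}$. For each generic $L$, expansion is an injective homomorphism $R_{\rm rat}\to R_L$ compatible with $\tau$.

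Consider the equation
$$\tau(\mathbf P)\,\mathbf U_{\theta_0}=\mathbf P,\tag{4.3}$$
for a series $\mathbf P$ supported on $N$ whose part of curve class zero is $1$. In curve class $\beta$ it reads
$$\big(1-y^{-\chi(\partial\beta,\beta)}x^{\partial\beta}\big)\mathbf P_\beta=\sum_{\beta'+\beta''=\beta,\ \beta''\ne0}\tau(\mathbf P_{\beta'})\,(\mathbf U_{\theta_0})_{\beta''}.$$
By induction on $r(\beta)$, it has a unique solution $\mathbf P\in R_{\rm rat}$. For the same reason, its only solution in $R_L$ is the expansion of $\mathbf P$. By (4.1), the $\deg$-expansion of $\mathbf P$ is $\mathbf S_{\theta_0}$.

Set $\mathsf Z=\mathbf P\,\mathbf Z^{\theta_0}\mathbf P^{-1}$. Its $\deg$-expansion is independent of $\theta_0$ by Lemma 4.2, so the same holds for $\mathsf Z$. Its components $\mathsf Z_\beta$ satisfy (1).

Now put $\mathbf P_t=\mathbf S_{\theta_t}^{-1}\mathbf S_{\theta_0}$ for generic $\theta_t$. By Lemma 4.2, this is the finite product of the factors $\mathbf W_{\theta_{t'}}^{\pm1}$ over the walls with $0<t'<t$. Lemma 4.2 and (4.1) give
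$$\mathbf Z^{\theta_t}=\mathbf P_t\,\mathbf Z^{\theta_0}\mathbf P_t^{-1},\qquad\tau(\mathbf P_t)\,\mathbf U_{\theta_0}=\mathbf U_{\theta_t}\mathbf P_t .$$
These are identities in $R$, so they hold in $R_L$.

By Lemma 4.5(1), $\mathbf P_t$ converges in $R_L$ as $t\to\infty$, and $\mathbf U_{\theta_t}\to1$. The limit solves (4.3), so it is the $L$-expansion of $\mathbf P$. Hence $\mathbf Z^{\theta_t}$ converges to the $L$-expansion of $\mathsf Z$, and Lemma 4.6 gives (2). The case $L=\deg$ gives the last claim. ∎

Let $\mathbb D=R\mathcal Hom(-,\mathcal O)[2]$.

**Corollary 4.7.** *The substitution $q^\alpha\mapsto q^{\mathbb D\alpha}$ takes $\mathsf Z_\beta$ to $\mathsf Z_{\mathbb D\beta}$.*

*Proof.* For $L=-\deg$, the $L$-stable pairs are those with no small subobject. By Section A.2, these are the duals of PT pairs. Duality preserves $R\mathrm{Hom}(E,E)_0$, so it preserves the invariants. Now apply Theorem 4.4 with $L=\deg$ and $L=-\deg$. ∎

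## 5. Crepant Resolutions

### 5.1. The McKay Correspondence

Assume from now on that $\mathcal X$ is hard Lefschetz. By [BKR01, CT08], there are a projective crepant resolution $f:Y\to X$ and an equivalence $\Phi:D^b(Y)\to D^b(\mathcal X)$. The equivalence is $\mathsf T$-equivariant and linear over $X$, and $\Phi(\mathcal O_Y)=\mathcal O_{\mathcal X}$. We suppress it from the notation, and write $H^i_Y$ for cohomology sheaves on $Y$.

Let $\mathcal T\subset\mathrm{Coh}(Y)$ be the torsion class of sheaves with $R^1f_*=0$, and let $\mathcal F$ be its right orthogonal. Sheaves in $\mathcal F$ have $f_*=0$. By [VdB04] and [Cal16, Section 1],
$$\mathrm{Coh}(\mathcal X)=\langle\mathcal F[1],\mathcal T\rangle .$$

A sheaf on $Y$ is *exceptional* if its support maps to a finite set. Exceptional sheaves generate $N_0(\mathcal X)$. Those in $\mathcal T$ have $\chi\ge0$, and the non-zero ones in $\mathcal F$ have $\chi<0$. So for exceptional $F$,
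$$\begin{aligned}F\in\mathcal T&\iff\chi\ge0\text{ on all quotients of }F,\\ F\in\mathcal F&\iff\chi<0\text{ on all non-zero subsheaves of }F.\end{aligned}\tag{5.1}$$

The variety $Y$ also satisfies Definition 2.1, by equivariant completion and resolution. On it we take $\mathcal G=\mathcal O$ and a very ample class $\omega$.

Let $\mathcal T_{\rm exc}$ consist of the exceptional sheaves in $\mathcal T$. A *Bryan–Steinberg pair* is a pair $E$ on $Y$ with $H^0_Y(E)\in\mathcal T_{\rm exc}$ and $\mathrm{Hom}(\mathcal T_{\rm exc},E)=0$. Since $H^1(Y,H^0_Y(E))=0$, these are the complexes $\mathcal O_Y\to F$ of [BS16]. We denote their series by $\mathsf Z^{\rm BS}$.

**Theorem 5.1.**

*(a) $\mathsf Z^{\rm DT}_0(\mathcal X)=\mathsf Z^{\rm DT}_0(Y)\,\mathsf Z^{\rm PT}_{\rm exc}(Y)\,\widetilde{\mathsf Z}^{\rm PT}_{\rm exc}(Y)$.*

*(b) Let $\beta$ be multi-regular with $r(\beta)\le d$, and let $0<\epsilon<1/d$. The expansions of $\mathsf Z_\beta$ with respect to $\deg$ and to $L=\omega+\epsilon\chi$ are, respectively,*
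$$\frac{\mathsf Z^{\rm DT}_\beta(\mathcal X)}{\mathsf Z^{\rm DT}_0(\mathcal X)}=\mathsf Z_\beta^{\rm PT}(\mathcal X)\qquad\text{and}\qquad\frac{\mathsf Z^{\rm DT}_{[\beta]}(Y)}{\mathsf Z^{\rm DT}_{\rm exc}(Y)}=\mathsf Z^{\rm BS}_{[\beta]}(Y).$$

Here $\omega$ is evaluated on the curve class in $Y$ of an element of $N_0(\mathcal X)$. We prove the theorem in the rest of this section.

### 5.2. Bryan–Steinberg Pairs on the Orbifold

The following is our version of the identification in [BCR22].

**Proposition 5.2.** *The function $L=\omega+\epsilon\chi$ is generic. For $\alpha\in N(Y)$ with $r(\alpha)\le d$, the equivalence $\Phi$ identifies the moduli spaces of Bryan–Steinberg pairs and of $L$-stable pairs of class $o+\alpha$. It preserves their invariants.*

*Proof.* Let $G$ be a one-dimensional small object on $\mathcal X$ with $r(G)\le d$. Writing $[-]_2$ for the two-dimensional support cycle, put
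$$e(G)=\omega(\partial G)=\omega\cdot H\cdot\big([H^0_Y(G)]_2-[H^{-1}_Y(G)]_2\big).$$
Every surface lying over a curve in $X$ has positive $\omega\cdot H$-degree. We will also use the following observation. If a sheaf is non-zero over the generic point of a curve in $X$, and has $f_*=0$ there, then its support contains a surface.

The number $\chi(\partial G)$ is the multiplicity of $\pi_*G=Rf_*G$, so it lies in $[0,d]$. Suppose it is zero. Then over the generic points of the support we have $H_Y^{-1}(G)\in\mathcal T\cap\mathcal F=0$ and $f_*H^0_Y(G)=0$. So $e(G)>0$. It follows that $L$ is generic, and that
$$\lambda(G)>0\iff e(G)\ge0 .$$

*Bryan–Steinberg pairs are $L$-stable.* Let $E$ be one. Its factors $\mathcal O_C$ and $Q$ lie in $\mathcal T$, so $E$ is a pair on $\mathcal X$.

Let $G\subset E$ be a non-zero small subobject on $\mathcal X$. Since $H^{-1}_Y(E)$ is torsion-free, the inclusion $H^{-1}_Y(G)[1]\subset E$ is zero. So $G\in\mathcal T$. It is not exceptional, by the definition of $E$, and $e(G)\ge0$.

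Let $G$ be a one-dimensional small quotient of $E$. Then $H_Y^0(G)$ is a quotient as well. It is exceptional, because $H^0_Y(E)$ is. So $H^{-1}_Y(G)$ is not exceptional, and $e(G)<0$.

*$L$-stable pairs are Bryan–Steinberg pairs.* Let $E$ be $L$-stable. By (2.1), $E$ lies in degrees $-1$ and $0$ on $Y$, and $H_Y^0(E)\in\mathcal T$.

The map $E\to H^0_Y(E)$ is an epimorphism on $\mathcal X$, because $\mathrm{Hom}(H_Y^{-1}(E)[2],G)=0$ for all small $G$. Its target has $e\ge0$. By stability the target is exceptional.

Let $K$ be the torsion subsheaf of $H^{-1}_Y(E)$. We have $\mathrm{Hom}(G[1],E)=0$ for small $G$, so $K\in\mathcal F$. The map $K[1]\to E$ is a monomorphism on $\mathcal X$, because small objects have no maps to the torsion-free sheaf $H_Y^{-1}(E)/K$. If $K\neq0$, then $K[1]$ is zero-dimensional on $\mathcal X$ or has $e<0$. Both contradict stability, so $K=0$.

Thus $H^{-1}_Y(E)=I_C(D)$, where $D$ is a combination of proper surfaces contracted by $f$. Since $\alpha\in N(Y)$, we have $D^2\cdot H=0$. On the preimage of a general member of $|H|$, the intersection form on contracted curves is negative definite. Hence $D=0$. So $E$ is a pair on $Y$, and $\mathrm{Hom}(\mathcal T_{\rm exc},E)=0$ by purity on $\mathcal X$.

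*Families.* A family of pairs on $Y$ is identified with $\mathcal O[1]$ outside a family of curves. Its transform is then a family of pairs on $\mathcal X$. This gives an equivariant morphism of moduli spaces, which is bijective on points.

Conversely, take a family of $L$-stable pairs over an Artinian base, trivial outside a curve $\Gamma\subset X$. Its determinant on $Y$ is trivialized outside $f^{-1}\Gamma$, and the trivialization extends on the closed fiber. Since $Rf_*\mathcal O_Y=\mathcal O_X$ and $X$ is normal,
$$H^i_{f^{-1}\Gamma}(Y,\mathcal O_Y)=H^i_\Gamma(X,\mathcal O_X)=0\qquad(i\le1).$$
So the trivialization extends uniquely over the base. The morphism is therefore étale, and hence an isomorphism.

Finally, linearity over $X$ identifies the cone of $\mathcal O_X\to Rf_*R\mathcal Hom(E,E)$ with its analogue on $\mathcal X$. So the virtual tangent classes agree, and Lemma 2.9(1) applies. ∎

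### 5.3. Curves on the Resolution

For a series $\mathbf W=\sum w_\alpha x^\alpha$ supported on $N(Y)$, with constant term $1$, set
$$\Delta(\mathbf W)=\frac{\sum w_\alpha\,y^{\chi(\alpha)}q^\alpha}{\sum w_\alpha\,y^{-\chi(\alpha)}q^\alpha}.$$
The Euler form vanishes on $N(Y)$. So $\Delta$ is multiplicative. On series of pairs with classes in $o+N(Y)$, conjugation by $\mathbf W$ is multiplication by $\Delta(\mathbf W)$.

Let $\mathbf O_{\mathcal X}$ and $\mathbf O_Y$ be the series $\mathbf W_{-r}$ of zero-dimensional sheaves on $\mathcal X$ and on $Y$. Since $\mathsf Z_0^{\rm PT}=1$, Lemma 4.1 gives, for multi-regular $\beta$,
$$\begin{aligned}\mathsf Z_0^{\rm DT}(\mathcal X)&=\Delta(\mathbf O_{\mathcal X}),&\mathsf Z_\beta^{\rm DT}(\mathcal X)&=\mathsf Z_0^{\rm DT}(\mathcal X)\,\mathsf Z_\beta^{\rm PT}(\mathcal X),\\ \mathsf Z_0^{\rm DT}(Y)&=\Delta(\mathbf O_Y),&\mathsf Z^{\rm DT}(Y)&=\mathsf Z_0^{\rm DT}(Y)\,\mathsf Z^{\rm PT}(Y).\end{aligned}\tag{5.2}$$

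Let $\mathbf E_s$ be the series of invariants $\mathsf A$ of exceptional sheaves that are semistable of slope $\chi/\omega=s$. Note that $\Delta(\mathbf E_0)=1$.

**Proposition 5.3.** *We have $\mathsf Z^{\rm PT}_{\rm exc}(Y)=\prod_{s>0}\Delta(\mathbf E_s)$ and $\mathsf Z^{\rm PT}(Y)=\mathsf Z^{\rm PT}_{\rm exc}(Y)\,\mathsf Z^{\rm BS}(Y)$.*

*Proof.* We apply Section 4 to $Y$, for curve classes of $\omega$-degree at most $d'$. Fix $0<\eta<1/d'$ and put $\theta_t=\chi+\eta\omega-tH$. This is generic outside a discrete set of $t$. Theorem 4.4 gives
$$\mathsf Z^{\rm PT}(Y)=\Delta(\mathbf S_{\theta_t})\,\mathbf Z^{\theta_t}.$$
For $t>1$, the non-exceptional terms of $\mathbf S_{\theta_t}$ have $\chi\ge t-1$. The exceptional part is $\prod_{s\ge0}\mathbf E_s$, since no slope lies in $(-\eta,0)$. So $\Delta(\mathbf S_{\theta_t})\to\prod_{s>0}\Delta(\mathbf E_s)$ as $t\to\infty$.

Fix a class of pairs, and suppose its semistable locus changes at $t$. Then the class is the sum of the classes of a non-exceptional semistable sheaf and a semistable pair. The sheaf has $\chi\ge t-1$. For the pair, $\chi(Q)\ge-1$, and $\chi(\mathcal O_C)$ is bounded below. So $t$ is bounded.

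As in Lemma 4.6, the semistable pairs for $t\gg0$ are then those satisfying two conditions:

- every non-zero exceptional subobject has $\chi<0$;
- every small quotient is exceptional and has $\chi\ge0$.

By (5.1), these are the Bryan–Steinberg pairs. Hence $\mathsf Z^{\rm PT}(Y)=\mathsf Z^{\rm BS}(Y)\prod_{s>0}\Delta(\mathbf E_s)$.

It remains to show that $\mathsf Z^{\rm BS}_{\rm exc}=1$. For a Bryan–Steinberg pair of exceptional class, $\mathcal O_C$ lies in $\mathcal T_{\rm exc}$, so $C$ is empty. Then $Q$ splits off because $H^1(Q)=0$, and so $Q=0$. ∎

Theorem 4.4, Propositions 5.2 and 5.3, and (5.2) together prove Theorem 5.1(b).

### 5.4. Points on the Orbifold

*Proof of Theorem 5.1(a).* A simple zero-dimensional sheaf on $\mathcal X$ lies in $\mathcal T$ or in $\mathcal F[1]$. In the first case $\chi$ and $\omega$ are non-negative on it and not both zero. In the second case $\chi>0$. There are finitely many classes of simple sheaves. So for $m\gg0$, the function $\rho=m\chi+\omega$ is positive on all non-zero zero-dimensional sheaves.

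We use the slope $\mu=\chi/\rho$. By (5.1), every zero-dimensional sheaf on $\mathcal X$ has a filtration with the following factors, in order:

1. shifts $F[1]$ of semistable exceptional sheaves of decreasing slopes $s<0$;
2. a zero-dimensional sheaf on $Y$;
3. semistable exceptional sheaves of decreasing slopes $s\ge0$.

The value of $\mu$ is $s/(ms+1)$ in cases 1 and 3, and $1/m$ in case 2. It strictly decreases along the list. There are no maps from a factor with larger $\mu$ to one with smaller $\mu$. So these factors are exactly the $\mu$-semistable objects.

The functor $F\mapsto\mathbb D_Y(F)[1]$ is an anti-equivalence from semistable exceptional sheaves of slope $s>0$ to the objects in case 1 of slope $-s$. It negates the curve class and preserves $\chi$. Theorem 3.4 and Remark 3.5 now give
$$\mathbf O_{\mathcal X}=\prod_{s>0}\widetilde{\mathbf E}_s\cdot\mathbf O_Y\cdot\prod_{s\ge0}\mathbf E_s .$$
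Apply $\Delta$, and use (5.2) and Proposition 5.3. ∎

## Appendix A. Moduli of Pairs

We prove the results of Section 2.2. Nothing here uses the invariants.

### A.1. Boundedness

*Proof of Lemma 2.4.* The sheaf $\pi_*(\mathcal G^\vee\otimes\mathcal O_C)$ is a quotient of a fixed sheaf on $\overline X$. So it has a filtration of bounded length by fixed twists of structure sheaves of subschemes of dimension at most one and degree at most $d$. The genus bound for projective curves gives (1).

For (3), the length of $Q$ is then bounded, and $\mathcal O_C$ lies in finitely many Hilbert schemes.

For (2), choose $c$ with $|\theta-\deg|\le c$ on all sheaves with $r\le d$. Then small subobjects of a semistable object have $\deg\le c$, and small quotients have $\deg\ge-c$. For a semistable sheaf this bounds the Harder–Narasimhan slopes for $\deg/r$, so these sheaves are bounded.

For a pair, it bounds $\mathcal O_C$, and it bounds the slopes of $Q$ from below. By boundedness and Serre vanishing, there is an $s_0>0$ such that sheaves with $r\le d$ and all slopes above $s_0$ have $H^1=0$. Let $Q'\subset Q$ be the part with slopes above $s_0$, including the torsion.

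Since $\mathrm{Ext}^1(Q',\mathcal O[1])=H^1(Q')^\vee=0$, the pair has a small subobject of class $[\mathcal O_C]+[Q']$. By (1), $\deg Q'$ is bounded above. So $Q$ is bounded, and so is the pair by (2.1). ∎

### A.2. Openness

A complex $E$ of rank $-1$ with trivial determinant is a pair exactly when its Tor-amplitude lies

- in $[-3,0]$ everywhere,
- in $[-2,0]$ outside a finite set, and
- in $[-1,-1]$ outside a closed subset of dimension at most one contained in $\mathcal X$.

Necessity follows from (2.1). Conversely, let $F$ have dimension at most one. The sheaves $\mathcal Ext^i(F,\mathcal O)$ vanish below the codimension. So at a generic point of the support of $F$ there are no maps $F\to E[-k]$ with $k\ge1$. Hence $H^{-3}(E)=H^{-2}(E)=0$, and $H^{-1}(E)$ is torsion-free.

These three conditions are open in families. By Serre duality, a pair is pure exactly when it has amplitude $[-2,0]$ everywhere. So purity is open, and is preserved by $\mathbb D$.

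The condition $\dim H^0(E)\le0$ is open, which settles $\theta=-r$. Let $\theta\in\Theta$. In a family of finite type, the quotients of $H^0(E)$ with $\theta<0$ have finitely many values of $(r,\deg)$. They form a union of components of projective Quot schemes. So the condition on quotients in Definition 2.3 is open. For sheaves of a fixed class with $\theta=0$, this is the whole condition.

Now let $E$ be a pure pair. A pure quotient $Q'$ of $H^0(\mathbb DE)$ dualizes to a subobject $\mathbb DQ'\subset E$. A small subobject $F\subset E$ dualizes to a map $H^0(\mathbb DE)\to\mathbb DF$ with zero-dimensional cokernel. So the condition on subobjects of $E$ is the condition on quotients of $\mathbb DE$ for $-\theta\circ\mathbb D$. This function lies in $\Theta$ because $\mathcal G$ is self-dual. Hence semistability is open.

### A.3. Framings and Affine Bundles

*Proof of Lemma 2.6.* Let $\mathfrak m$ be the ideal of a fixed point of $\overline{\mathcal X}\setminus\mathcal X$. Set
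$$V(E)=R\Gamma\big(\overline{\mathcal X},E\otimes\mathfrak m^k\mathcal G^\vee(nH)\big),\qquad k\gg n\gg0 .$$
For a bounded family of non-zero small objects, this is non-zero and concentrated in degree zero. The same holds for $\mathcal O[1]$, since $\mathfrak m^k\mathcal G^\vee(nH)$ has only $H^1$. By (2.1), $V$ is a framing.

Call a stack *basic* if it is a quotient of a quasi-affine scheme by some $GL_n$. By [Gro17], such stacks have the resolution property, and a stack quasi-projective over a basic stack is basic.

The evaluation map $V(E)\otimes\mathcal G(-nH)\to E$ is surjective on $H^0$. So $E$ is functorially the cone of a map of coherent sheaves
$$\varphi:K\to V(E)\otimes\mathcal G(-nH).$$
Let $\mathfrak P$ be a finite type open substack of triples $(K,V,\varphi)$ that contains these, and whose cones have no negative self-extensions. By the Quot construction, $[\mathfrak P/\mathsf T]$ is basic.

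Taking cones maps $\mathfrak P$ to the stack of complexes, and this map has affine diagonal. Omit the factor $B\mathbb G_m$ in the case of pairs. The composite from $\mathfrak M_\alpha$ to the stack of complexes is then quasi-affine. Hence $\mathfrak M_\alpha\to\mathfrak P$ is quasi-affine. It follows that the quotient of $P$ by its torus is basic, say $[B/GL_n]$.

Write $B$ as the non-vanishing locus of an equivariant map $\phi:\overline B\to U$, with $\overline B$ affine and $U$ a representation. Then
$$\{(b,\psi)\in\overline B\times U^\vee:\psi(\phi(b))=1\}$$
is affine, and is an equivariant affine bundle over $B$. This is Jouanolou's trick. The induced bundle $\widetilde P\to P$ is a cohomologically affine algebraic space, hence an affine scheme. ∎

### A.4. Good Moduli Spaces

*Proof of Proposition 2.7.* The objects of $\mathcal C^\theta$ are those with $\theta=0$ whose subobjects all have $\theta\le0$. This gives the closure properties. By Sections A.1 and A.2, the stacks are open and of finite type. They have affine diagonal, since negative Ext groups vanish.

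*Existence.* By [AHH23, Theorem A], a separated good moduli space exists if the stack is $\Theta$-reductive and $\mathsf S$-complete. Concretely, let $A$ be a discrete valuation ring essentially of finite type over $\mathbb C$, with uniformizer $\varpi$. Let $B$ be $A[t]$ or $A[s,t]/(st-\varpi)$, with its usual grading. We must extend a $\mathbb G_m$-equivariant family $E^\circ$ over the closed fixed point of $\operatorname{Spec}B$.

Uniqueness follows from the affine diagonal. Flat families of coherent sheaves extend, by pushforward [AHH23, Lemmas 7.16 and 7.17]. We reduce pairs to this case.

The family $E^\circ$ is identified with $\mathcal O[1]$ outside the pullback of a closed subset $\Gamma\subset X_A$, proper over $A$ with fibers of dimension at most one. Here we use that small subquotients of a pair vanish wherever the pair is $\mathcal O[1]$. Choose a Cartier divisor $D\supset\Gamma$ in $\overline X_A$, flat over $A$.

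After multiplying $D$, the identification on its complement extends to an equivariant map $E^\circ\to\mathcal O(D)[1]$. On each fiber this map is injective on $H^{-1}$. So $E^\circ=[\mathcal O(D)\to G^\circ]$ for a flat family of coherent sheaves $G^\circ$.

Extend $G^\circ$ and the map by pushforward. Outside $\Gamma$ the extension is $\mathcal O(D)\to\mathcal O(D)/\mathcal O$. So the central fiber is again a pair.

It remains to check semistability of the central fiber. It is the associated graded object of a filtration of a semistable object. For $B=A[t]$, the graded pieces have the same classes as over the fraction field, so they have $\theta=0$. In the other case it is the associated graded of two opposite filtrations of semistable objects, and the two sets of inequalities again force $\theta=0$ on each piece. So the pieces are semistable.

*Properness.* Let $M'\to M_\alpha$ be the projective map obtained from a slope on $\mathcal C^\theta$. If $M_\alpha^{\mathsf T}$ is proper, so is $M'^{\mathsf T}$. Conversely, the stable summands of a fixed polystable object are fixed. So $M_\alpha^{\mathsf T}$ is covered by the images of $M'^{\mathsf T}$ and of the spaces $M_{\alpha_1}^{\mathsf T}\times M_{\alpha_2}^{\mathsf T}$, for non-trivial decompositions of $\alpha$.

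Thus, once properness is known for the proper divisors of $\alpha$, it holds for $M_\alpha^{\mathsf T}$ if and only if it holds for $M'^{\mathsf T}$. We induct on $r$, treating sheaves first. The walls are locally finite, so it suffices to find one $\theta\in\Theta$ for each class where properness holds.

For sheaves take $\theta=\deg-sr$. Our fixed locus is open in the fixed locus of the projective moduli space on $\overline{\mathcal X}$. It is also closed, because fixed sheaves are supported on $X_0$, and so are their flat limits. The same argument applies to zero-dimensional sheaves and to Hilbert schemes.

Starting from ideal sheaves, induction on $\deg$ now gives properness for $(-r)$-semistable pairs, and hence for PT pairs. PT pairs of a given class are the $(\theta_0-tr)$-semistable pairs for $t\gg0$. This is Lemma 4.6, whose proof uses only Lemma 2.4. ∎
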